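\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\Kbar{{\bar K}}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\Kum{Kum}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\NS{NS}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Tr{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
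\newtheorem{cons}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Bad reduction of varieties of Kummer type]{Primes at which every hyperk\"ahler variety\\ of Kummer type has bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 2$ and let $p$ be an odd prime dividing $n+1$. We show that no hyperk\"ahler variety of $\Kum_n$-type has good reduction in residue characteristic $p$, however ramified the base may be. Thus the odd characteristics to which this deformation type specializes are exactly those prime to $n+1$. We make no assumption on the polarization, on the Picard rank, or on the cohomology of the special fiber.

The obstruction comes from the automorphisms that act trivially on $H^2$. Using the fixed loci of symplectic involutions and Markman's twisted sheaf, we find such an automorphism of order $p$ that would have to be the identity on the special fiber of a smooth model, although it acts nontrivially on $\ell$-adic cohomology.
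\end{abstract}

\maketitle

\section{Introduction}

Given an abelian surface $A$, the generalized Kummer variety $K_n(A)$ parametrizes the subschemes of $A$ of length $n+1$ whose sum is zero. Over $\C$ it is a hyperk\"ahler variety of dimension $2n$ \cite{Bea}, and its deformations are said to be of \emph{$\Kum_n$-type}. For $n\geq2$, the polarized varieties of this type have four moduli, and the general one does not come from an abelian surface.

A basic arithmetic question about a deformation type is in which characteristics it occurs: for which primes $p$ does some member have good reduction? For $\mathrm{K3}^{[n]}$-type the answer is every prime, because the Hilbert scheme of points on a smooth family of surfaces is smooth. The Kummer construction gives a smooth family when $p\nmid n+1$. Work on Kummer type in positive characteristic is usually carried out under this hypothesis or a stronger one; see for instance \cite{FuLi,Zou}. To our knowledge, it has not been decided for any $n\geq 2$ whether the remaining primes are a defect of the construction or of the deformation type.

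For $n=1$ it is the construction that is at fault. Schr\"oer \cite{Sch} shows that $K_1(A)$ is singular in characteristic $2$. Nevertheless, by Lazda--Skorobogatov \cite{LS} and Matsumoto \cite{Mat}, the Kummer surface of an abelian surface with good reduction at $2$ has good reduction after a finite extension.

In this paper, we show that in higher dimension the whole deformation type is obstructed:

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $n\geq 2$, let $p$ be an odd prime dividing $n+1$, and let $R$ be a discrete valuation ring of mixed characteristic $(0,p)$ with fraction field $K$. No variety of $\Kum_n$-type over $K$ is the generic fiber of
\begin{enumerate}[{\rm (a)}]
\item a smooth proper scheme over $R$, or
\item a smooth proper algebraic space over $R$ with projective special fiber.
\end{enumerate}
\end{thm}

For example, no fourfold of Kummer type has potentially good reduction at $3$. The special fiber in Theorem~\ref{thm:intro} is not required to be symplectic, to have the expected Hodge numbers, or to have torsion-free crystalline cohomology. As a consequence, we answer the question above for all odd primes:

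\begin{cor}[Corollary~\ref{cor:primes}]
Let $n\geq 2$ and let $p$ be an odd prime. Some variety of $\Kum_n$-type has a smooth proper model over a discrete valuation ring of mixed characteristic $(0,p)$ if and only if $p\nmid n+1$.
\end{cor}

Here the model is a scheme. We do not settle the case $p=2$, nor the case of algebraic spaces with non-projective special fiber; see Remark~\ref{rmk:limits}.

\medskip

A variety $X$ of $\Kum_n$-type carries an action of $\Gamma\cong(\Z/(n+1)\Z)^4$ that is trivial on $H^2$ \cite{BNWS,HT}. This group has two roles. By Oguiso \cite{Ogu}, it acts faithfully on the full cohomology of $X$. By Markman \cite{Mar}, it is a group of torsion points on an abelian fourfold $T$ attached to $X$. For fourfolds that come from sheaves on an abelian surface, Frei and Honigs \cite{FH} compare the two roles to compute the Galois action on $H^4$. We compare them modulo $p$, where torsion points can collide:

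\begin{thm}[Proposition~\ref{prop:gamma}, Theorem~\ref{thm:trivial}]\label{thm:introtrivial}
Let $n,p,R,K$ be as in Theorem~\ref{thm:intro}, and let $\cX$ be any smooth proper algebraic space over $R$ whose generic fiber $X$ is of $\Kum_n$-type. After the change of base described in Setting~\ref{setting}, some $\gamma\in\Gamma$ of order $p$ reduces to zero in the N\'eron model of $T$. Every such $\gamma$ acts trivially on the function field of the special fiber of $\cX$.
\end{thm}

The proof estimates a single number in two ways. Let $\omega$ be a volume form on $\cX$, let $\tau$ be a suitably scaled generator of $H^2(X,\cO_X)$, and put $\lambda=\int_X\omega\tau^n$. The symplectic involutions of $X$ fix subvarieties of about half the dimension of $X$, studied by Hassett--Tschinkel \cite{HT}, Kamenova--Mongardi--Oblomkov \cite{KMO} and Floccari \cite{Flo}. Integrating over these subvarieties and applying duality, we find that $\lambda^{-1}\in R$. On the other hand, we express $2\lambda$ through a $\Gamma$-invariant algebraic cycle with integer coefficients. If $\gamma$ acted nontrivially on the special fiber, an Artin--Schreier argument would then put $2\lambda$ in the maximal ideal.

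\subsubsection*{Outline}
Section~\ref{sec:complex} collects what we need about fixed loci and about Markman's sheaf over $\C$. In Section~\ref{sec:cycle} we construct the invariant cycle. In Section~\ref{sec:gamma} we find the element $\gamma$, and in Section~\ref{sec:volume} we prove the two estimates. Theorem~\ref{thm:intro} is deduced in Section~\ref{sec:proof}.

\subsubsection*{Notation}
We fix $n\geq2$ and set $N:=n+1$. A smooth projective variety over a field of characteristic zero is of $\Kum_n$-type if it descends to a finitely generated subfield and becomes deformation equivalent to $K_n(A)$ under some embedding of that subfield in $\C$. We write $q$ for the Beauville--Bogomolov--Fujiki form.

For a smooth projective variety $Y$ of dimension $d$, we denote by $\int_Y$ the trace map of Serre duality on $H^d(Y,\Omega^d_Y)$. Over $\C$ it equals $\pm(2\pi i)^{-d}\langle-,[Y]\rangle$, where $[Y]$ is the fundamental class. Signs of this kind will play no role.

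\section{Varieties of Kummer type over $\C$}\label{sec:complex}

In this section and the next, $X$ is a complex projective variety of $\Kum_n$-type. Recall that
\[
H^2(K_n(A),\Z)=\mu(H^2(A,\Z))\oplus\Z\delta .
\]
The sum is orthogonal, $\mu$ is an isometry onto its image, $2\delta$ is the class of the divisor of non-reduced subschemes, and $q(\delta,\delta)=-2N$.

\begin{defn}
A pair $(\sigma,\tau)\in H^0(X,\Omega^2_X)\times H^2(X,\cO_X)$ is \emph{normalized} if $q(\sigma,\tau)=(2\pi i)^2$.
\end{defn}

If $(\sigma,\tau)$ is normalized, then so is $(c\sigma,c^{-1}\tau)$ for every $c\neq0$.

\subsection{Fixed loci of involutions}

The subvarieties in the next lemma are among those described in \cite{KMO}. For $j=\lceil n/2\rceil$, formula \eqref{eq:double} and the argument we give for it are due to Floccari \cite{Flo}.

\begin{lemma}\label{lem:W}
Let $j\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$. There is a smooth, simply connected subvariety $W_j\subset X$ of dimension $2j$ with the following properties.
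\begin{enumerate}[{\rm (a)}]
\item Every normalized pair satisfies $\int_{W_j}\sigma^j\tau^j=\pm 2^jj!$.
\item If $a\in H^2(X,\Z)$ and $q(a,H^2(X,\Z))\subset 2N\Z$, then
\[
a|_{W_j}\in \NS(W_j)+2N\,H^2(W_j,\Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
First let $X=K_n(A)$. Choose $\Sigma\subset A[2]$ of cardinality $N-2j\in\{0,1,2\}$. Use a translation to identify $X$ with the fiber of $A^{[N]}\to A$ over the sum of the points of $\Sigma$. Then $-1$ induces an involution of $X$ that is trivial on $H^2$. Let $W$ be the closure of the locus of reduced subschemes
\[
\Sigma\cup\{\pm x_1,\dots,\pm x_j\}.
\]
It is a component of the fixed locus, hence smooth and symplectic. It is birational to $S^{[j]}$, where $S$ is the Kummer surface of $A$. So $W$ is hyperk\"ahler of $\mathrm{K3}^{[j]}$-type, and the birational map induces an isometry on $H^2$ \cite{Huy}.

Automorphisms that are trivial on $H^2$ deform with the manifold \cite[Thm.~2.1]{HT}, and their fixed loci form smooth families. Hence $W$ deforms along every deformation of $X$. By the generalized Fujiki relation \cite[\S1]{Huy}, there is a constant $C$ with $\langle a^{2j},[W]\rangle=Cq(a,a)^j$ for all $a\in H^2(X,\Z)$.

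To find $C$, note that $W$ is birational to its image in the symmetric product $A^{(N)}$. This image is covered by $A^j$ with degree $2^jj!$, and $\mu(u)$ pulls back to $2\sum_i \mathrm{pr}_i^*u$ on $A^j$. Therefore
\[
C=\frac{4^j}{2^jj!}\cdot\frac{(2j)!}{2^j}=2^j\cdot\frac{(2j)!}{2^jj!}.
\]
The last fraction is the Fujiki constant of $W$. Using a K\"ahler class to fix the sign, we obtain
\begin{equation}\label{eq:double}
q_W(a|_W,b|_W)=2q(a,b)\qquad\text{for }a,b\in H^2(X,\Z).
\end{equation}

Now choose $c\in A[2]\setminus\Sigma$ and general points $x_2,\dots,x_j\in A$. Adding to $\Sigma\cup\{\pm x_2,\dots,\pm x_j\}$ a varying subscheme of length two supported at $c$ gives a curve $L\cong\mathbb P^1$ in $W$. It satisfies $\delta\cdot L=-1$ and $\mu(u)\cdot L=0$. The map $W\dashrightarrow S^{[j]}$ is an isomorphism near $L$. It carries $L$ to the curve along which one point moves on the exceptional curve of $S$ over $c$ and the other points are constant. That exceptional curve therefore defines a class $e\in H^2(W,\Z)$ which is $q_W$-dual to $L$, and so
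\begin{equation}\label{eq:e}
q_W(e,b|_W)=b\cdot L=\frac{q(\delta,b)}{2N}\qquad\text{for }b\in H^2(X,\Z).
\end{equation}

For arbitrary $X$, transport $W$, $\delta$ and $e$ along a deformation, and let $W_j:=W$. Equations \eqref{eq:double} and \eqref{eq:e} are preserved. Since $\sigma$ and $\tau$ are isotropic, the Fujiki relation on $W$ gives
\[
\langle\sigma^j\tau^j,[W]\rangle=j!\,\bigl(2q(\sigma,\tau)\bigr)^j,
\]
which is (a). By \eqref{eq:double} and \eqref{eq:e}, the integral class $\delta|_W-4Ne$ is orthogonal to the symplectic form $\sigma|_W$, so it lies in $\NS(W)$. Every class $a$ as in (b) is congruent modulo $2N$ to a multiple of $\delta$, and (b) follows.
\end{proof}

\subsection{Markman's abelian fourfold and twisted sheaf}\label{sec:markman}

Let $V:=H^1(A,\Z)\oplus H^1(A,\Z)^*$, with its natural even unimodular symmetric form. Its half-spin modules $S^+=H^{\mathrm{even}}(A,\Z)$ and $S^-=H^{\mathrm{odd}}(A,\Z)$ are also even unimodular lattices of rank $8$. By triality, each $y\in S^+$ defines an endomorphism $m_y$ of $V\oplus S^-$ that exchanges the summands. It sends $x\in V$ to the Clifford product $x\cdot y$, and
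\begin{equation}\label{eq:clifford}
m_ym_{y'}+m_{y'}m_y=(y,y').
\end{equation}
Let $w=(1,0,-N)\in S^+$, so that $(w,w)=-2N$ in the convention of \cite{Mar}, and put
\[
\Gamma:=m_w^{-1}(S^-)/V\subset V_\R/V,\qquad \Gamma\cong(\Z/N\Z)^4.
\]

The moduli space of rank one torsion-free sheaves on $A$ with Chern character $w$ is $M_A=A^{[N]}\times\hat A$. Let $E_A$ be the relative $\mathcal Ext^1$ sheaf of two copies of the universal sheaf on $M_A\times M_A$. It is reflexive of rank $2N$, and locally free off the diagonal.

\begin{thm}[Markman {\cite[\S\S1.4, 12, 13]{Mar}}]\label{thm:markman}
The group $\Gamma$ acts faithfully on $X$ and trivially on $H^2(X,\Z)$. There is a complex structure on $V_\R$ for which $T:=V_\R/V$ is an abelian fourfold, and the following hold.
\begin{enumerate}[{\rm (a)}]
\item The subspaces $V^{1,0}$ and $V^{0,1}$ are isotropic for the symmetric form on $V$.
\item There is a class $h\in w^\perp\subset S^+$, corresponding to a polarization of $X$, such that $\psi:=m_wm_h$ is an endomorphism of $T$ with $\psi^2=-d<0$. Each of its eigenvalues $\pm\sqrt{-d}$ has multiplicity two on $\Lie T$.
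\item Let $M:=(X\times T)/\Gamma$, where $\gamma(x,t)=(\gamma x,t-\gamma)$, and view $X=X\times\{0\}$ inside $M$. The triple $(M_A,K_n(A),E_A)$ deforms to a triple $(M,X,E)$, through twisted reflexive sheaves on the square of the moduli space that are locally free off the diagonal.
\end{enumerate}
\end{thm}

The algebra $\mathcal End(E)$ is algebraic by GAGA. We need two topological invariants of $E$. For a twisted vector bundle $G$ of rank $r$, the projective bundle $\mathbb P(G)$ has a class $\beta(G)\in H^2(-,\mu_r)$ which lifts the Brauer class of $G$. It also determines the rational class
\[
\kappa_2(G):=\tfrac1{2r}\ch_2(\mathcal End\,G).
\]
For an untwisted bundle these are $\pm c_1$ modulo $r$ and $\ch_2-c_1^2/2r$. Deleting the diagonal from $X\times X$ does not change cohomology in degree at most $4$, so we regard the invariants of $E|_{X\times X}$ as classes on $X\times X$.

\begin{lemma}\label{lem:E}
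\begin{enumerate}[{\rm (a)}]
\item The component of $\kappa_2(E|_{X\times X})$ in $H^{0,2}(X)\otimes H^{2,0}(X)$ is $-(2\pi i)^{-2}\,\tau\otimes\sigma$, for any normalized pair $(\sigma,\tau)$.
\item The Brauer class of $E|_{M\times W_j}$ is pulled back from a class $\alpha\in\Br(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute on $K_n(A)$. Let $(u_i)$ and $(u_i^\vee)$ be dual bases of $H^2(A,\Z)$. Modulo terms of degree greater than $2$ on $K_n(A)$, the universal ideal sheaf on $K_n(A)\times A$ has Chern character
\[
\ch(\mathcal I)=1-N(1\otimes\mathrm{pt})-\textstyle\sum_i\mu(u_i)\otimes u_i^\vee+\delta\otimes \mathrm{pt}.
\]
Off the diagonal, Grothendieck--Riemann--Roch gives $\ch(E_A)$ as minus the pushforward of $\ch(\mathcal I)^\vee\ch(\mathcal I)$ along $A$. So, modulo terms of degree greater than $2$ on either factor,
\[
\ch(E_A)=2N+\delta\otimes1-1\otimes\delta-\textstyle\sum_i\mu(u_i)\otimes\mu(u_i^\vee).
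\]
The component of $\kappa_2$ in $H^2\otimes H^2$ is therefore
\[
-\textstyle\sum_i\mu(u_i)\otimes\mu(u_i^\vee)+\frac1{2N}\,\delta\otimes\delta,
\]
which is minus the tensor dual to $q$. This description is invariant under deformation, and it gives (a).

The same computation shows that $\beta(E|_{X\times X})$ is the reduction of $a\otimes1-1\otimes a$, for a class $a$ as in Lemma~\ref{lem:W}(b). Since $W_j$ is simply connected,
\[
H^2(M\times W_j,\mu_{2N})=H^2(M,\mu_{2N})\oplus H^2(W_j,\mu_{2N}),
\]
and this group is unchanged by deleting the diagonal copy of $W_j$. The second component of $\beta(E|_{M\times W_j})$ is the reduction of $-a|_{W_j}$. By Lemma~\ref{lem:W}(b) it comes from a line bundle, so it vanishes in $\Br(W_j)$.
\end{proof}

\section{An invariant correspondence}\label{sec:cycle}

Let $W$ be one of the varieties $W_j$, and put $r:=2N$. If $E$ were untwisted, we could use a product of $n$ copies of its second Chern class. In general the Chern classes of $E$ have denominators at the primes dividing $N$, which are the primes we care about. The following construction removes the twist at the cost of a factor of $2$.

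\begin{cons}\label{cons}
Fix $y_0\in W$. Let $U\subset M\times W^n$ be the set of $(x,y_1,\dots,y_n)$ with $x\neq y_i$ for $0\leq i\leq n$. Its complement has codimension $2n+4$. Let $E_i$ be the pullback of $E$ to $U$ along the map $(x,y_1,\dots,y_n)\mapsto(x,y_i)$. By Lemma~\ref{lem:E}(b), we may regard $E_0,\dots,E_n$ as vector bundles of rank $r$ twisted by the same class $\alpha$.

Let $\rho\colon P\to U$ be the $n$-fold fiber power of the Severi--Brauer scheme of lines in $E_0$. It carries tautological $\alpha$-twisted line bundles $L_1,\dots,L_n$. The bundles $E_i\otimes L_i^{-1}$ and $L_1\otimes L_i^{-1}$ on $P$ are untwisted, so we may define an integral class
\[
z:=\rho_*\Bigl(c_1(L_1\otimes L_2^{-1})\cdot\prod_{i=2}^nc_1(L_1\otimes L_i^{-1})\cdot\prod_{i=1}^nc_r(E_i\otimes L_i^{-1})\Bigr).
\]
Its codimension is $n+nr-n(r-1)=2n$, so $z\in\CH^{2n}(U)=\CH^{2n}(M\times W^n)$. Choose a cycle representing $z$. Let $Z$ be its pullback under the \'etale $\Gamma$-cover
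\[
X\times T\times W^n\to M\times W^n.
\]
\end{cons}

The cycle $Z$ has integer coefficients, and it is $\Gamma$-invariant as a cycle, not only up to rational equivalence. As a correspondence it induces a map
\[
Z_*\colon H^0(X,\Omega^{2n})\to H^0(T\times W^n,\Omega^{2n}).
\]
We write $\sigma_i$ for the pullback of $\sigma|_W$ from the $i$-th factor of $W^n$.

\begin{prop}\label{prop:cycle}
Let $(\sigma,\tau)$ be a normalized pair and let $\omega\in H^0(X,\Omega^{2n})$. Then
\[
(Z_*\omega)|_{\{0\}\times W^n}=\pm2\Bigl(\int_X\omega\tau^n\Bigr)\,\sigma_1\wedge\dots\wedge\sigma_n.
\]
\end{prop}

\begin{proof}
The left side depends only on the rational cohomology class of $z|_{X\times W^n}$. We give each $\alpha$-twisted bundle rational Chern classes by formally tensoring it with $(\det E_0)^{-1/r}$. The usual identities hold for these classes, as one checks after pulling back to a Severi--Brauer scheme that splits $\alpha$.

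Put $x_i:=-c_1(L_i)$. By the projective bundle formula, the pushforward of $c_r(E_i\otimes L_i^{-1})\,x_i^k$ along the $i$-th factor of $P$ is $c_{k+1}(E_i-E_0)$. Write
\[
(x_2-x_1)^2\prod_{i=3}^n(x_i-x_1)=\sum_{k_1+\dots+k_n=n}a_{k}\,x_1^{k_1}\cdots x_n^{k_n}.
\]
Then $a_{(1,\dots,1)}=-2$ and
\begin{equation}\label{eq:z}
z=\sum_k a_k\prod_{i=1}^nc_{k_i+1}(E_i-E_0).
\end{equation}
All classes in \eqref{eq:z} have codimension at most $2n$, so they extend uniquely to $M\times W^n$. We restrict them to $X\times W^n$.

The projection
\[
H^*(X\times W^n,\C)\to H^{0,*}(X)\otimes H^{*,0}(W^n)
\]
is a ring homomorphism, and the action of a cycle on $\omega$ depends only on its image. The projection kills divisor classes, since $H^{0,1}(X)=0$. So it kills every term of \eqref{eq:z} in which some $k_i$ is zero, and only $k=(1,\dots,1)$ remains. It also kills the Chern classes of $E_0$, since they come from $X$. Hence $c_2(E_i-E_0)$ has the same image as $-\kappa_2(E_i)$, namely $(2\pi i)^{-2}\tau\otimes\sigma_i$ by Lemma~\ref{lem:E}(a). The image of $z$ is thus
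\[
-2(2\pi i)^{-2n}\,\tau^n\otimes(\sigma_1\wedge\dots\wedge\sigma_n).
\]
Multiplying by $\omega$ and evaluating on $[X]$ gives the formula.
\end{proof}

\section{The reduction of $\Gamma$}\label{sec:gamma}

We now pass to mixed characteristic. The first step is to arrange that the results over $\C$ apply.

\begin{setting}\label{setting}
Let $p$ be an odd prime dividing $N$. Let $R$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$, fraction field $K$ and algebraically closed residue field $k$. Fix an isomorphism $\Kbar\cong\C$. Let $\cX$ be a smooth proper algebraic space over $R$, with special fiber $X_0$, whose generic fiber $X$ becomes a projective variety of $\Kum_n$-type over $\C$.

A smooth proper model over an arbitrary discrete valuation ring of mixed characteristic $(0,p)$ yields data of this kind. Indeed, the model descends to the induced valuation ring of a finitely generated subfield $K_0$, which we may take to have an embedding in $\C$ as in the definition of $\Kum_n$-type. Extend this ring to a complete one whose residue field is the algebraic closure of its countable residue field. The new fraction field $K$ has the cardinality of the continuum, so the embedding of $K_0$ extends to an isomorphism $\Kbar\cong\C$. For $K_0$ large enough, these steps preserve the properties of being a scheme and of having projective special fiber.
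\end{setting}

We will freely replace $K$ by finite extensions. In particular, we assume that the objects of Sections~\ref{sec:complex} and~\ref{sec:cycle} are defined over $K$, including the points of $\Gamma$, a normalized pair, and the geometric components of the cycles $Z$. We also assume that $T$ has semistable reduction, and we let $\cT$ be the identity component of its N\'eron model. This is a semiabelian scheme, and its formation commutes with further extensions.

An abelian fourfold in characteristic $p$ can have $p^4$ points killed by $p$. So the next result does not follow from counting alone.

\begin{prop}\label{prop:gamma}
There is an element $\gamma\in\Gamma$ of order $p$ that lies in the kernel of $\cT(R)\to\cT(k)$.
\end{prop}

We use the following facts about spinors in dimension $8$ \cite[Chs.~III and IV]{Che}. Let $F$ be a field. For a nonzero isotropic vector $y$ in $S^+_F$ or $S^-_F$, the space $V_y:=\{x\in V_F: x\cdot y=0\}$ is maximal isotropic, and every maximal isotropic subspace arises in this way. If $V_y\cap V_{y'}=0$, then $y$ and $y'$ lie in the same half-spin module and $(y,y')\neq0$.

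\begin{proof}
The formal group $\hat\cT$ of $\cT$ is $p$-divisible of dimension $4$, so its height is at least $4$. Its Tate module $\Lambda$ is a saturated submodule of $V\otimes\Z_p$, and $\Lambda/p\Lambda\subset V/pV=T[p]$ is the group of $p$-torsion points that reduce to zero. Since $p\mid N$, the reduction $\bar w$ of $w$ modulo $p$ is a nonzero isotropic vector. By the definition of $\Gamma$ we have $\Gamma[p]=V_{\bar w}$.

Suppose that $\Lambda/p\Lambda\cap V_{\bar w}=0$. Then $\Lambda$ has rank $4$, so $\hat\cT\cong\hat{\mathbb G}_m^4$. This has two consequences.

First, $\psi$ preserves $\Lambda$, and its trace on $\Lambda$ equals its trace on $\Lie T$. This trace is zero by Theorem~\ref{thm:markman}(b).

Second, $\Lambda$ is isotropic. Indeed, by Theorem~\ref{thm:markman}(a) the symmetric form on $V$ is a morphism of Hodge structures $V\otimes V\to\Z(1)$. So it comes from a homomorphism $T\to\hat T$ and the Weil pairing. After a finite extension, its restriction to $\Lambda\cong\Z_p(1)^4$ is a Galois equivariant pairing with values in $\Z_p(1)$. Such a pairing vanishes, because the cyclotomic character of $K$ has infinite image.

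Thus $\Lambda\otimes\Q_p=V_y$ for a primitive isotropic vector $y$ in $S^+\otimes\Z_p$ or $S^-\otimes\Z_p$, and $\Lambda/p\Lambda=V_{\bar y}$. Our supposition forces $y\in S^+\otimes\Z_p$ and $(y,w)\neq0$. For $x\in\Lambda$, both $x$ and $\psi x$ are killed by $m_y$, so \eqref{eq:clifford} gives
\[
0=m_ym_wm_hx=(y,w)\,m_hx-(y,h)\,m_wx.
\]
Applying $m_w$, whose square is a scalar, we see that $\psi$ acts on $\Lambda$ by a scalar. That scalar is zero because the trace is zero. This contradicts $\psi^2=-d$.
\end{proof}

\section{Volume forms on a smooth model}\label{sec:volume}

We remain in Setting~\ref{setting}. The divisor $X_0$ is irreducible and principal, so a suitable multiple of a volume form on $X$ is a nowhere vanishing section
\[
\omega\in H^0(\cX,\Omega^{2n}_{\cX/R}).
\]

Let $\eta$ be the generic point of $X_0$. As a separated algebraic space, $\cX$ is a scheme near this point of codimension one. By properness, each $\gamma\in\Gamma$ extends to a morphism $\cU\to\cX$ on an open subspace $\cU$ containing $X$ and $\eta$. Since $\gamma$ is symplectic, $\gamma^*\omega=\omega$, so this morphism is \'etale and sends $\eta$ to $\eta$. Hence $\Gamma$ acts on the valuation ring $\cO_{\cX,\eta}$ and on its residue field $k(X_0)$.

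\begin{thm}\label{thm:trivial}
Let $\gamma\in\Gamma$ be as in Proposition~\ref{prop:gamma}. Then $\gamma$ acts trivially on $k(X_0)$.
\end{thm}

The proof occupies the rest of this section. We will twice use the reduced fiber theorem \cite{BLR}: if a flat $R$-scheme of finite type has geometrically reduced generic fiber, then after a finite extension of $K$ its normalization has reduced special fiber. This normalization then commutes with further finite extensions.

\subsection{A bound from the fixed loci}

For $j\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$, choose a flat projective model of $W_j$ over $R$. After a blow-up with center in the special fiber, the inclusion $W_j\subset X$ extends to a morphism to $\cX$ \cite[\S5.7]{RG}. Extending $K$ and normalizing, we obtain morphisms
\[
\cW_j\to\cX,
\]
where $\cW_j$ is a normal projective model of $W_j$ with reduced special fiber. The locus $\cW_j^{\mathrm{sm}}$ that is smooth over $R$ has complement of codimension at least two.

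Rescale the normalized pair $(\sigma,\tau)$ to $(\pi^m\sigma,\pi^{-m}\tau)$, with $m\in\Z$ chosen so that:
\begin{enumerate}[(i)]
\item $\sigma|_{W_j}$ extends to a regular relative $2$-form on $\cW_j^{\mathrm{sm}}$ for both values of $j$;
\item for at least one $j$, this form is nonzero on some component $W_0$ of the special fiber of $\cW_j^{\mathrm{sm}}$.
\end{enumerate}
With this choice, set
\[
\lambda:=\int_X\omega\tau^n\in K^\times.
\]

\begin{prop}\label{prop:bound}
We have $\lambda^{-1}\in R$.
\end{prop}

\begin{proof}
The space $H^{2j}(X,\cO_X)$ is spanned by $\tau^j$. So the image of $H^{2j}(\cX,\cO_\cX)$ in it is $R\,b_j\tau^j$ for some $b_j\in K^\times$.

By (i), the form $\sigma^j/j!$ is regular on $\cW_j^{\mathrm{sm}}$, since its coefficient in local coordinates is a Pfaffian. The relative dualizing sheaf of the normal scheme $\cW_j$ is reflexive, so $\sigma^j/j!$ is a global section of it. It therefore pairs with $H^{2j}(\cW_j,\cO)$ to give values in $R$. Pairing it with the pullback of $b_j\tau^j$ and using Lemma~\ref{lem:W}(a), we get $2^jb_j\in R$. As $p$ is odd, $b_j\in R$ for both values of $j$.

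Grothendieck duality for $\cX\to\Spec R$ shows that cup product and trace give a perfect pairing of $R$-modules
\[
H^{2j}(\cX,\cO_\cX)/\mathrm{torsion}\ \times\ H^{2n-2j}(\cX,\Omega^{2n}_{\cX/R})/\mathrm{torsion}\longrightarrow R.
\]
Take $j=\lfloor n/2\rfloor$, so that $n-j=\lceil n/2\rceil$. The two modules are generated by $b_j\tau^j$ and $b_{n-j}\,\omega\tau^{n-j}$. Hence $b_jb_{n-j}\lambda\in R^\times$, and the claim follows.
\end{proof}

\subsection{Traces along the invariant cycle}

Let $W=W_j$ for an index $j$ as in (ii), and let $Z$ be the cycle of Construction~\ref{cons} for this $W$. Let $O$ be the local ring of the smooth $R$-scheme $\cT\times_R(\cW_j^{\mathrm{sm}})^n$ at the generic point of $\cT_k\times W_0^n$. It is a discrete valuation ring with uniformizer $\pi$, and its fraction field is $F:=K(T\times W^n)$.

\begin{prop}\label{prop:trace}
Let $\gamma$ be as in Proposition~\ref{prop:gamma}. If $\gamma$ acts nontrivially on $k(X_0)$, then, after a finite extension of $K$,
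\[
Z_*\omega\in\pi\,\Omega^{2n}_{O/R}.
\]
\end{prop}

\begin{proof}
Let $g$ be the automorphism $(x,t,y)\mapsto(\gamma x,t-\gamma,y)$ of $X\times T\times W^n$. It covers a translation of $\cT\times_R(\cW_j^{\mathrm{sm}})^n$ which is the identity on the special fiber. So $g$ acts on $O$, and
\begin{equation}\label{eq:inertia}
g^*\theta\equiv\theta\pmod\pi\qquad\text{for all }\theta\in\Omega^{2n}_{O/R}.
\end{equation}

A component $C$ of $Z$ has the same dimension as $T\times W^n$. If it does not dominate $T\times W^n$, then $C_*\omega=0$. Otherwise $C_*\omega$ is the trace from $K(C)$ to $F$ of the pullback of $\omega$. Since $Z$ is $g$-invariant, it is an integral combination of sums over $g$-orbits of components. It is therefore enough to treat the sum over one orbit of dominant components.

Let $B$ be the integral closure of $O$ in the product of the function fields of the components in this orbit. It is finite over $O$, and $g$ acts on it. By the reduced fiber theorem, we may assume that
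\[
B/\pi B=\kappa_1\times\dots\times\kappa_s
\]
is a product of fields. As $k$ is perfect, $B$ is then essentially smooth over $R$. The trace therefore preserves integral forms:
\begin{equation}\label{eq:trace}
\Tr(\Omega^i_{B/R})\subset\Omega^i_{O/R}\qquad\text{for all } i.
\end{equation}
In top degree this is duality for a finite morphism of smooth $R$-schemes. The other degrees follow by taking wedge products with forms of complementary degree on $O$.

By properness, the projection to $X$ extends to $f\colon\Spec B\to\cX$. We must show that $\Tr(f^*\omega)$ is divisible by $\pi$. Call a factor $\kappa_i$ \emph{generic} if $f$ sends it to $\eta$. We have $fg=\gamma f$ over $K$, and $\gamma$ acts on $\cO_{\cX,\eta}$, so $g$ permutes the generic factors. On any other factor, $f^*\omega$ vanishes modulo $\pi$, because there it is the pullback of a $2n$-form from the generic point of a $k$-variety of dimension less than $2n$.

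By assumption, $\gamma$ has order $p$ on the field $k(X_0)$ of characteristic $p$. By Artin--Schreier theory, there is $u\in k(X_0)$ with $\gamma^*u=u+1$. Choose $\tilde u\in B$ whose reduction is $f^*u$ on each generic factor. Checking one factor at a time, we find
\[
f^*\omega\equiv g^*(\tilde u\,f^*\omega)-\tilde u\,f^*\omega\pmod{\pi\,\Omega^{2n}_{B/R}}.
\]
Put $\theta:=\Tr(\tilde u\,f^*\omega)$, which lies in $\Omega^{2n}_{O/R}$ by \eqref{eq:trace}. The trace commutes with $g^*$. So \eqref{eq:trace} and \eqref{eq:inertia} give
\[
\Tr(f^*\omega)\equiv g^*\theta-\theta\equiv0\pmod\pi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trivial}]
Suppose that $\gamma$ acts nontrivially on $k(X_0)$. The module $\Omega^{2n}_{O/R}$ is graded by degree in the differentials of $\cT$. The part of $Z_*\omega$ of degree zero is constant along $T$, because $T$ is proper. By Proposition~\ref{prop:cycle}, this part is
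\[
\pm2\lambda\,\sigma_1\wedge\dots\wedge\sigma_n.
\]
By (i) and (ii), the form $\sigma_1\wedge\dots\wedge\sigma_n$ lies in $\Omega^{2n}_{O/R}$ and is nonzero modulo $\pi$. This remains true after finite extensions of $K$. Proposition~\ref{prop:trace} now gives $2\lambda\in\pi R$. Since $p$ is odd, this contradicts Proposition~\ref{prop:bound}.
\end{proof}

\section{Nonexistence of smooth models}\label{sec:proof}

It remains to pass from the function field of $X_0$ to its cohomology. When $\cX$ is projective over $R$, the next lemma follows from the theorem of Matsusaka and Mumford \cite{MM}, since $\gamma$ preserves every polarization. For non-projective models we must exclude the possibility that $\gamma$ acts as a flop.

\begin{lemma}\label{lem:extend}
In Setting~\ref{setting}, let $\gamma\in\Gamma$ have order $p$ and act trivially on $k(X_0)$. Suppose that $\cX$ is a scheme or that $X_0$ is projective. Then $\gamma$ extends to an automorphism of $\cX$ which is the identity on $X_0$.
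\end{lemma}

\begin{proof}
It suffices to extend $\gamma$ to a morphism $\cX\to\cX$. Let $\cU$ be as in Section~\ref{sec:volume}. Its complement has codimension at least two. The map $\gamma$ is the identity on its special fiber $U_0$, and in particular it preserves $\cU$.

\medskip\noindent\textit{Case 1: $\cX$ is a scheme.}
Let $x\in X_0$. Since $\cX$ is regular and separated, the complement of an affine neighborhood of $x$ is the support of a Cartier divisor. So this neighborhood is the nonvanishing locus $\cX_s$ of a section $s$ of a line bundle $\cL$.

The automorphism $\gamma$ acts trivially on $\Pic X\subset H^2(X_\C,\Z)$, and $\Pic\cU\to\Pic X$ is injective. Hence there is an isomorphism $\varphi\colon\gamma^*\cL\to\cL$ on $\cU$. Its $p$-fold iterate is multiplication by a unit of $\cO(\cU)=R$. On $U_0$, the map $\varphi$ is multiplication by a function whose $p$-th power is constant, so it is multiplication by some $c\in k^\times$.

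The section $s':=\varphi(\gamma^*s)$ extends to $\cX$, and $s'|_{X_0}=c\,s|_{X_0}$. Thus $x\in\cX_{s'}$. Now $\gamma$ maps $\cX_{s'}\cap\cU$ into the affine scheme $\cX_s$, so by normality it extends to $\cX_{s'}$.

\medskip\noindent\textit{Case 2: $X_0$ is projective.}
Let $G\subset\cX\times_R\cX$ be the closure of the graph of $\gamma$. By Chow's lemma and de Jong's theorem \cite[\S5]{dJ}, there is a Galois alteration $G'\to G$, with group $H$, such that $G'$ is a regular projective $R$-scheme. Let $f_1,f_2\colon G'\to\cX$ be the two projections.

Fix a prime $\ell\neq p$, and let
\[
\xi\in H^2(\cX,\Q_\ell(1))=H^2(X_0,\Q_\ell(1))
\]
be the class of an ample line bundle on $X_0$. The group $H^2(X,\Q_\ell(1))$ injects into $H^2(X_\Kbar,\Q_\ell(1))$, because $H^1(X_\Kbar,\Q_\ell)=0$ and $K$ has $\ell$-cohomological dimension one. So $\gamma$ fixes $\xi|_X$, and $f_1^*\xi-f_2^*\xi$ vanishes on the generic fiber of $G'$. By absolute purity, it is a $\Q_\ell$-linear combination of the classes of the components of the special fiber. Apply a $\Q$-linear retraction $\Q_\ell\to\Q$ to the coefficients and average over $H$. We obtain an $H$-invariant vertical $\Q$-divisor $D$ such that
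\begin{equation}\label{eq:D}
D\cdot C=f_1^*\xi\cdot C-f_2^*\xi\cdot C
\end{equation}
for every curve $C$ in the special fiber of $G'$.

Since $\gamma$ preserves $\cO_{\cX,\eta}$, the same components dominate $X_0$ under $f_1$ and under $f_2$. They correspond to the extensions of this valuation, so $H$ permutes them transitively. After subtracting a multiple of the special fiber, we may assume that none of them occurs in $D$. Then $D$ is exceptional for both $f_1$ and $f_2$. By \eqref{eq:D}, $-D$ is $f_1$-nef and $D$ is $f_2$-nef. The negativity lemma (see \cite[\S2]{BMP} for excellent schemes), applied to the Stein factorizations of $f_1$ and $f_2$, gives $D\geq0$ and $D\leq0$.

So $D=0$, and \eqref{eq:D} shows that $f_1$ and $f_2$ contract the same curves. No curve in $G$ is contracted by both projections. Hence the first projection $G\to\cX$ is finite. It is also birational and $\cX$ is normal, so it is an isomorphism.
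\end{proof}

\begin{thm}\label{thm:main}
Let $p$ be an odd prime dividing $n+1$, and let $R$ be a discrete valuation ring of mixed characteristic $(0,p)$. Let $\cX$ be a smooth proper algebraic space over $R$ which is a scheme or has projective special fiber. Then the generic fiber of $\cX$ is not of $\Kum_n$-type.
\end{thm}

\begin{proof}
Otherwise we may assume that we are in Setting~\ref{setting}. By Proposition~\ref{prop:gamma}, Theorem~\ref{thm:trivial} and Lemma~\ref{lem:extend}, some $\gamma\in\Gamma$ of order $p$ extends to an automorphism of $\cX$ that is the identity on $X_0$. By smooth and proper base change, $\gamma$ acts trivially on
\[
H^*(X_\Kbar,\Q_\ell)\cong H^*(X_0,\Q_\ell)
\]
for $\ell\neq p$. But by Oguiso's theorem \cite{Ogu}, the automorphism group of a complex manifold of $\Kum_n$-type acts faithfully on its total cohomology with complex coefficients. This is a contradiction.
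\end{proof}

\begin{cor}\label{cor:primes}
Let $p$ be an odd prime. There is a smooth proper scheme over a discrete valuation ring of mixed characteristic $(0,p)$ with generic fiber of $\Kum_n$-type if and only if $p\nmid n+1$.

Moreover, if a smooth proper scheme over an integral Noetherian scheme $S$ has generic fiber of $\Kum_n$-type in characteristic zero, then every odd prime dividing $n+1$ is invertible on $S$.
\end{cor}

\begin{proof}
Suppose that $p\nmid N$, and let $\mathcal A$ be an abelian surface over $\Z_p$. The translation map $\mathcal A\times K_n(\mathcal A)\to\mathcal A^{[N]}$ is a base change of multiplication by $N$, so it is \'etale. Its target is smooth, and hence $K_n(\mathcal A)$ is smooth and projective over $\Z_p$. The converse is Theorem~\ref{thm:main}.

For the last statement, the local ring of $S$ at a point of characteristic $p$ is dominated by a discrete valuation ring of the function field of $S$. We apply Theorem~\ref{thm:main} over this ring.
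\end{proof}

\begin{rmk}
Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} show that a projective degeneration of complex hyperk\"ahler manifolds with finite monodromy on $H^2$ can be filled in smoothly, after a base change and a bimeromorphic modification. The fibers of the new family are projective, though the family need not be. This is the reason for including case (b) in Theorem~\ref{thm:intro}. At an odd prime dividing $n+1$, no condition on Galois representations can produce such a filling, even if one may replace the variety by another of the same deformation type.
\end{rmk}

\begin{rmk}\label{rmk:limits}
We used that $p$ is odd to discard the powers of $2$ in Lemma~\ref{lem:W}(a) and Proposition~\ref{prop:cycle}. We do not know whether Theorem~\ref{thm:main} holds for $p=2$ and odd $n\geq3$; its analogue for $n=1$ is false. The hypothesis that $\cX$ be a scheme or have projective special fiber enters only in Lemma~\ref{lem:extend}.
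\end{rmk}

\end{document}
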